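\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorema}{Theorem A}
\newtheorem*{theoremb}{Theorem B}
\newtheorem*{theoremc}{Theorem C}
\newtheorem*{question1}{Question 1}
\newtheorem*{question2}{Question 2}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\dv}{\operatorname{div}}

\title{Robust transitivity and robust minimality\\ do not imply ergodicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
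We construct real-analytic, volume preserving, partially hyperbolic diffeomorphisms which are not ergodic, although both of their strong foliations are $C^1$-robustly minimal. They exist in every dimension at least seven. In every dimension at least five we obtain non-ergodic examples which are $C^1$-robustly topologically mixing. This answers in the negative the question, raised by Tahzibi, of whether a smooth robustly transitive conservative diffeomorphism must be ergodic. The examples have no ergodic component of positive volume and no physical measure.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $M$ be a closed connected manifold with a volume form, and let $m$ be the associated probability measure. A diffeomorphism is \emph{conservative} if it preserves $m$. There are two classical ways of saying that such a system is indecomposable. It is \emph{transitive} if it has a dense orbit, and \emph{ergodic} if its invariant measurable sets have measure $0$ or $1$.

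Ergodicity implies transitivity. Furstenberg \cite{Fur} showed that the converse fails, even for minimal analytic maps of $\T^2$. The transitivity of his example does not survive perturbation, and one may hope that a transitivity which does survive forces ergodicity.

\begin{definition}
A diffeomorphism $f$ has a property \emph{robustly} if every diffeomorphism in some neighborhood of $f$ in $\mathrm{Diff}^1(M)$ has it. A conservative $C^2$-diffeomorphism $f$ is \emph{stably ergodic} if all conservative $C^2$-diffeomorphisms which are $C^1$-close to $f$ are ergodic.
\end{definition}

Robust transitivity and stable ergodicity have been studied side by side. Each of them forces a dominated splitting \cite{BDP,AM}. Blenders were introduced to obtain the first \cite{BD}, and are a main tool for the second \cite{ACW}. The robustly transitive maps of Bonatti and Viana \cite{BV} were shown to be stably ergodic by Tahzibi \cite{Tah1}. On surfaces a robustly transitive map is Anosov \cite{Man}, hence ergodic when it is conservative and $C^2$. Tahzibi asked whether, in general, a robustly transitive conservative $C^2$-diffeomorphism is ergodic, see \cite{Tah1,Tah2}.

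The known criteria need more than a topological hypothesis. Burns and Wilkinson \cite{BW} assume center bunching and essential accessibility. Obata \cite{Oba} combines chain-hyperbolicity with a condition on the Lyapunov exponents. In his theorem B, the first hypothesis makes the strong unstable foliation dynamically minimal, so that almost every orbit is dense, and the second provides local ergodicity. Cooper \cite{Coo} works with an expansion on average condition. N\'u\~nez and Rodriguez Hertz \cite{NR1,NR2} proposed the minimality of an expanding foliation as a $C^1$-generic mechanism for stable ergodicity, and established this in dimension three.

Robust minimality of both strong foliations is a much stronger requirement than robust transitivity; see \cite{BDU,PS,CP} for settings in which it is known to hold. We prove that even this property does not give ergodicity.

\begin{definition}
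A diffeomorphism, or a countable group of diffeomorphisms, is \emph{nowhere ergodic} if it has an invariant measurable function, defined almost everywhere, all of whose level sets have zero volume.
\end{definition}

For a conservative diffeomorphism this means that no ergodic component has positive volume.

\begin{theorema}
For every $d\geq 7$ there is a real-analytic conservative diffeomorphism $f$ of a closed connected $d$-manifold such that:
\begin{enumerate}
\item $f$ is partially hyperbolic and center bunched;
\item its strong stable and strong unstable foliations are both robustly minimal;
\item $f$ is nowhere ergodic.
\end{enumerate}
\end{theorema}

Such a map is robustly topologically mixing. If we only ask for this property, the dimension can be lowered.

\begin{theoremb}
For every $d\geq 5$ there is a real-analytic, conservative, partially hyperbolic diffeomorphism of a closed connected $d$-manifold which is robustly topologically mixing and nowhere ergodic.
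\end{theoremb}

So the answer to Tahzibi's question is negative. To our knowledge, no smooth conservative diffeomorphism was known to be robustly transitive and not ergodic.

Recall that an invariant probability measure is \emph{physical} if it describes the forward statistics of a set of points of positive volume.

\begin{theoremc}
The diffeomorphisms of theorems A and B have no physical measure. On the other hand, for every conservative $C^2$-diffeomorphism which is $C^1$-close to the one in theorem A, almost every orbit is dense and almost every ergodic component has full support.
\end{theoremc}

Theorem A shows that essential accessibility in \cite{BW} cannot be replaced by the robust density of every accessibility class. It also shows that genericity cannot be dropped from the mechanism of \cite{NR2}. Our examples are not essentially accessible, so they do not decide the conjecture of Pugh and Shub that accessibility implies ergodicity. By \cite{ACW}, they are $C^1$-limits of stably ergodic diffeomorphisms.

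The proof has two ingredients. The first turns an action of a finitely generated group on a torus, which need not preserve any measure, into a conservative partially hyperbolic diffeomorphism which inherits its invariant functions. We suspend the action and let an Anosov automorphism drive a walk along the leaves of the suspension. The volume distortion of the action is compensated in the strong unstable direction. This is a smooth counterpart of random walks along orbits with position dependent probabilities, as in \cite{CG,KS}.

The second ingredient is the choice of the action. For theorem B it is a dissipative Anosov diffeomorphism, whose non-ergodicity goes back to Gurevich and Oseledets \cite{GO}. For theorem A it is a fiber product of surface groups acting on a product of circles. Any one coordinate can be expanded at any point. To expand several coordinates at once, we have to move the point slightly. An open set leaves room for this, while a set of positive measure need not.

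The idea of using the strong unstable direction to select orbits with center expansion is due to Pujals and Sambarino \cite{PS}, with a saddle version by Pi\~neyr\'ua \cite{Pin}. The use of iterated function systems to obtain robust transitivity comes from the theory of blenders \cite{BD,NP}.

We end with two questions left open by this work.

\begin{question1}
Is every robustly transitive conservative $C^2$-diffeomorphism in dimension three, or four, ergodic?
\end{question1}

\begin{question2}
Is there a chain-hyperbolic conservative $C^2$-diffeomorphism, in the sense of \cite{Oba}, which is not ergodic?
\end{question2}

\section{Preliminaries}
\label{prelim}

\subsection{Partial hyperbolicity}

A diffeomorphism $f$ is \emph{partially hyperbolic} if it has a dominated splitting $TM=E^{ss}\oplus E^c\oplus E^{uu}$, where $E^{ss}$ and $E^{uu}$ are non-trivial and are respectively uniformly contracted and uniformly expanded. This is a $C^1$-open condition. The extremal bundles are tangent to invariant foliations $\cW^{ss}$ and $\cW^{uu}$.

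The map is \emph{center bunched} if, for some metric, both $\|Df|_{E^{ss}}\|$ and $\|(Df|_{E^{uu}})^{-1}\|$ are everywhere smaller than $\|Df|_{E^c}\|^{-1}\|(Df|_{E^c})^{-1}\|^{-1}$. A foliation is \emph{minimal} if all its leaves are dense. If $\cW^{uu}$ is minimal, then $f$ is topologically mixing.

\subsection{Moves and their simulation}

Let $T=\R^p/\Z^p$ and $k\in\{1,2\}$. Put $C=\R^k\times T$, with points $c=(z,y)$, and
\[
C_0=\{|z|\leq 1\},\qquad C_1=\{|z|\leq 2\}.
\]
The universal cover of $C$ is $V=\R^k\times\R^p$, and we use the same letters for objects in $C$ and for their lifts. We fix a decomposition of $V$ into subspaces $V_0,V_1,\dots$, called \emph{factors}, where $V_0=\R^k$ and the other factors span $\R^p$. The norm of a vector in $V$ is the largest Euclidean norm of its components in the factors. On products we use the maximum norm. All balls are closed.

A \emph{move} is a map of $C$ of the form
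\[
G(z,y)=(sz+z_0,\gamma(y)),
\]
where $s>0$, $z_0\in\R^k$ and $\gamma$ is a diffeomorphism of $T$. It is \emph{split} if its lifts to $V$ are products of diffeomorphisms of the factors.

Suppose that $[-2,2]^2\times C$ is embedded in a closed manifold $M$ of the same dimension. We write $(\xi,\zeta,c)$ for the corresponding coordinates.

\begin{definition}
\label{simulation}
Let $\cS$ be a finite set of moves and $\theta>0$. A partially hyperbolic diffeomorphism $g$ of $M$ with $\dim E^{uu}=1$ \emph{$\theta$-simulates} $\cS$ if there are $\ell>0$ and $n\geq 1$ with the following properties.
\begin{enumerate}[label=(S\arabic*)]
\item Every arc of length $\ell$ in a leaf of $\cW^{uu}$ contains the graph of a $\theta$-Lipschitz map $\xi\mapsto(\zeta(\xi),c(\xi))$ from $[-1,1]$ to $[-\theta,\theta]\times C$, with $c(0)\in C_0$.
\item For every $G\in\cS$ there is a $\theta$-Lipschitz map $(\alpha,\beta,e):[-1,1]^2\times C_1\to\R^2\times V$, of norm at most $\theta$, such that
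\begin{equation}
\label{branch}
g^n\big(\alpha(\xi',\zeta,c),\,\zeta,\,c\big)=\big(\xi',\,\beta(\xi',\zeta,c),\,G(c)+e(\xi',\zeta,c)\big).
\end{equation}
\end{enumerate}
When we say that $g^{-1}$ $\theta$-simulates $\cS$, the roles of $\xi$ and $\zeta$ are exchanged.
\end{definition}

We call the correspondence (\ref{branch}) the \emph{branch} of $G$. It is a restriction of $g^n$ to a thin strip near $\{\xi=0\}$. The next proposition is proved in section \ref{construction}.

\begin{proposition}
\label{realization}
Let $\Gamma$ be a finitely generated group of orientation preserving analytic diffeomorphisms of $T$. Suppose that $k=2$, or that $k=1$ and $\Gamma$ is cyclic. Let $\cS$ be a finite set of moves with $\gamma\in\Gamma$, and let $\theta>0$. Then there are a closed connected analytic manifold $M$ of dimension $2+k+p$, an analytic conservative diffeomorphism $f$ of $M$ and a neighborhood $\cU$ of $f$ in $\mathrm{Diff}^1(M)$ such that:
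\begin{enumerate}
\item $f$ is partially hyperbolic and center bunched;
\item for every $g\in\cU$, both $g$ and $g^{-1}$ $\theta$-simulate $\cS$;
\item if $\Gamma$ is nowhere ergodic, then so is $f$.
\end{enumerate}
\end{proposition}

\subsection{Growth of discs}
\label{discs}

In this subsection $g$ $\theta$-simulates a finite set $\cS$ of split moves, and $r\in(0,1/20]$ is fixed. The phrase ``$\theta$ is small'' refers to a bound which depends only on $r$ and $\cS$.

Let $E$ be a sum of factors, possibly $\{0\}$ or $V$, and let $E'$ be the sum of the remaining ones. We write $c=c_E+c_{E'}$ and $G=G_E\times G_{E'}$. The ball of radius $\rho$ around $c_E$ in $E$ is denoted by $B_E(c,\rho)$.

\begin{definition}
An \emph{$E$-disc} with center $c$ is the graph of a $\frac12$-Lipschitz map
\[
[-r,r]\times B_E(c,r)\to[-r,r]\times E',\qquad (\xi,w)\mapsto(\zeta,w'),
\]
whose $E'$-component at $(0,c_E)$ is $c_{E'}$. It is \emph{based} if $c\in C_0$. \emph{Backward} discs are defined in the same way, with $\xi$ and $\zeta$ exchanged.
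\end{definition}

By (S1), when $\theta$ is small every unstable arc of length $\ell$ contains a based $\{0\}$-disc.

\begin{lemma}
\label{transform}
Let $G\in\cS$, let $D$ be a based $E$-disc with center $c$, and let $c'_E\in E$. Suppose that for some $K\geq1$ with $\theta\leq r/(10K)$:
\begin{enumerate}[label=(\roman*)]
\item $G_E^{-1}$ is $\frac1{10K}$-Lipschitz on $B_E(c',2r)$, and $G_E^{-1}(c'_E)\in B_E(c,r/2)$;
\item $G_{E'}$ is $K$-Lipschitz on $B_{E'}(c,r)$.
\end{enumerate}
Let $D'$ be the set of images of points of $D$ by the branch of $G$ which lie over $[-r,r]\times B_E(c',r)$. Then $D'$ is an $E$-disc, and $g^{-n}:D'\to D$ is $\frac12$-Lipschitz.
\end{lemma}

\begin{proof}
Put $a=1/(10K)$ and $F=[-r,r]\times B_E(c,r)$. For $(\xi,w)\in F$, let $\sigma(\xi,w)\in[-r,r]\times C_1$ be the pair formed by the last two coordinates of the point of $D$ over $(\xi,w)$. The map $\sigma$ is $1$-Lipschitz.

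Fix $(\xi',w')\in[-r,r]\times B_E(c',r)$. The branch sends the point over $(\xi,w)$ to a point over $(\xi',w')$ exactly when $(\xi,w)$ is fixed by
\[
\Xi(\xi,w)=\Big(\alpha\big(\xi',\sigma(\xi,w)\big),\ G_E^{-1}\big(w'-e_E(\xi',\sigma(\xi,w))\big)\Big).
\]
The first component has norm at most $\theta$, and the second lies within $r/2+2ar\leq r$ of $c_E$. Thus $\Xi$ maps $F$ into itself. It is $\theta$-Lipschitz in $(\xi,w)$ and $(a+\theta)$-Lipschitz in $(\xi',w')$. So it has a unique fixed point, which depends on $(\xi',w')$ with Lipschitz constant
\[
\frac{a+\theta}{1-\theta}\leq a+2\theta\leq\frac12 .
\]

By (\ref{branch}) and (ii), the remaining coordinates of the image point are then Lipschitz in $(\xi',w')$ with constant $K(a+2\theta)+\theta\leq\frac12$. Also $|\beta|\leq\theta\leq r$. Hence $D'$ is an $E$-disc. The distance between two points of a disc equals the distance between the points over which they lie, and this gives the last assertion.
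\end{proof}

We now describe moves which add new directions to a disc. Let $V=E_1\oplus E_2\oplus E_3$, where each $E_i$ is a sum of factors and $V_0\subset E_1\oplus E_2$.

\begin{definition}
\label{adapted}
A split move $G=G_1\times G_2\times G_3$ is \emph{adapted} to $(E_1,E_2,E_3)$ at $\bar c\in C_0$ if there are $K\geq1$ and $c_1'\in E_1$ such that:
\begin{enumerate}[label=(M\arabic*)]
\item $G_1^{-1}$ is $\frac1{10K}$-Lipschitz on the ball of radius $2r$ around $c'_1$, and maps it into $B_{E_1}(\bar c,r/10)$;
\item $\|DG_2\|\leq K$ and $\|(DG_2)^{-1}\|\leq\frac1{10}$ at every point of $B_{E_2}(\bar c,2r)$;
\item $G_3$ is $1$-Lipschitz on $B_{E_3}(\bar c,2r)$;
\item for every $w\in B_{E_2}(\bar c,r)$, the $V_0$-component of $c_1'+G_2(w)$ has norm at most $\frac12$.
\end{enumerate}
\end{definition}

The two expanding directions play different roles. The direction $E_2$ must be expanded at the given point. The direction $E_1$ only has to be expanded somewhere nearby, since the disc already has a definite size along $E_1$.

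Fix a finite $\frac r{10}$-dense subset $\cN$ of $C_0$.

\begin{proposition}
\label{growth}
Suppose that $\cS$ contains a move adapted to $(E_1,E_2,E_3)$ at each point of $\cN$, and that $\theta$ is small. If an open set $U\subset M$ contains a based $E_1$-disc, then $g^{jn}(U)$ contains a based $(E_1\oplus E_2)$-disc for every large $j$.
\end{proposition}

\begin{proof}
Put $E=E_1\oplus E_2$. By a \emph{pair} we mean a based $E_1$-disc $D$ together with an $E$-disc $\hat D\supset D$ with the same center. We first show how to pass from one pair to another.

Let $c$ be the center of the pair. Take $\bar c\in\cN$ within $r/10$ of $c$, and a move $G\in\cS$ adapted at $\bar c$. By (M1), (M2) and (M3), lemma \ref{transform} applies to $D$, with the point $c_1'$. It gives an $E_1$-disc $D'$, whose center we call $c'$.

Consider the point of $D'$ over $(0,c_1')$. Its preimage in $D$ has $|\xi|\leq\theta$, and its $E_1$-component lies in $B_{E_1}(\bar c,r/10)\subset B_{E_1}(c,r/5)$. As $D$ is a $\frac12$-Lipschitz graph, the $E_2$-component $w$ of this preimage verifies
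\[
|w-c_{E_2}|\leq r/10,\qquad |w-\bar c_{E_2}|\leq r/5,\qquad |c'_{E_2}-G_2(w)|\leq\theta .
\]
By (M4), the disc $D'$ is based.

By (M2), the map $G_2^{-1}$ is $\frac1{10}$-Lipschitz on the ball of radius $3r$ around $G_2(w)$. Indeed, the preimage of a segment of length $3r$ starting at $G_2(w)$ is too short to leave $B_{E_2}(\bar c,2r)$. Hence $G_E^{-1}$ is $\frac1{10}$-Lipschitz on $B_E(c',2r)$, and it maps $c'_E$ into $B_E(c,r/2)$. Together with (M3), this allows us to apply lemma \ref{transform} to $\hat D$, with the constant $K=1$. We obtain an $E$-disc $\hat D'$.

The points of $D'$ are images of points of $\hat D$ by the branch of $G$, and they lie over $[-r,r]\times B_E(c',r)$. Therefore $D'\subset\hat D'$, and $(D',\hat D')$ is a pair. Moreover $g^{-n}(D')\subset D$, and $g^{-n}:\hat D'\to\hat D$ is $\frac12$-Lipschitz.

Now let $D_0\subset U$ be a based $E_1$-disc. Keep the $\zeta$- and $E_3$-components of the map which defines it, and let the $E_2$-coordinate vary freely in its ball of radius $r$. This defines $\hat D_0$ such that $(D_0,\hat D_0)$ is a pair. Repeating the step above gives pairs $(D_j,\hat D_j)$. The set $g^{-jn}(\hat D_j)\subset\hat D_0$ has diameter at most $2r\cdot2^{-j}$, and it meets the compact set $D_0\subset U$. So it is contained in $U$ for all large $j$.
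\end{proof}

\begin{definition}
\label{connecting}
A split move $G$ \emph{connects} $\bar c$ to $\bar c'$ along $E$ if, for suitable lifts:
\begin{itemize}
\item $G_E^{-1}$ is $\frac1{10}$-Lipschitz on $B_E(\bar c',3r)$ and maps it into $B_E(\bar c,r/4)$;
\item $G_{E'}$ is $1$-Lipschitz on $B_{E'}(\bar c,2r)$ and maps it into $B_{E'}(\bar c',r/4)$.
\end{itemize}
\end{definition}

\begin{lemma}
\label{crossing}
Suppose that for all $\bar c,\bar c'\in\cN$ some move of $\cS$ connects $\bar c$ to $\bar c'$ along $E$, and that $\theta$ is small. If $D$ is a based $E$-disc and $D^-$ is a based backward $E'$-disc, then $g^n(D)\cap D^-\neq\emptyset$.
\end{lemma}

\begin{proof}
Let $c$ and $c'$ be the centers of $D$ and $D^-$. Take points $\bar c$ and $\bar c'$ of $\cN$ within $r/10$ of them, and a move connecting $\bar c$ to $\bar c'$. Put
\[
F=[-r,r]\times B_E(c',r),\qquad F'=[-r,r]\times B_{E'}(c',r).
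\]
Lemma \ref{transform}, with $K=1$, gives an $E$-disc $D'\subset g^n(D)$ which is a graph over $F$. Its $E'$-coordinates lie within $r/4+r/10+\theta\leq r$ of $c'_{E'}$. So $D'$ is the graph of a contraction $F\to F'$, while $D^-$ is the graph of a contraction $F'\to F$. The fixed point of their composition gives a point of $D'\cap D^-$.
\end{proof}

\section{Proof of theorem A}

Let $\Lambda=\langle a_1,b_1,a_2,b_2\mid[a_1,b_1][a_2,b_2]\rangle$ be the fundamental group of a closed hyperbolic surface of genus two. It acts on the circle $S^1=\partial\mathbb H^2$, which we identify analytically with $\R/\Z$. Let $Q$ be the free group on $a_1,a_2$, let $q:\Lambda\to Q$ be the homomorphism which kills $b_1$ and $b_2$, and put $\Lambda_0=\ker q$. We use four classical facts; see \cite{Nic} for background on Fuchsian groups.

\begin{enumerate}[label=(F\arabic*)]
\item For every $y\in S^1$ there is $\gamma\in\Lambda$ with $\gamma'(y)>10$. This holds because $\Lambda$ is cocompact.
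\item The pairs (repelling fixed point, attracting fixed point) of the hyperbolic elements of $\Lambda_0$ are dense in $S^1\times S^1$. This holds because a non-trivial normal subgroup of $\Lambda$ has limit set $S^1$.
\item The diagonal action of $\Lambda$ on $S^1\times S^1$ is ergodic for the Lebesgue measure class \cite{Hop}.
\item For almost every $y\in S^1$, a geodesic ray ending at $y$ projects to a ray in $\mathbb H^2/\Lambda_0$ which eventually leaves every compact set. Indeed, a normal cover of a closed surface with non-amenable deck group is transient for Brownian motion \cite{LS}, and transience is equivalent to the conical limit set having measure zero \cite{Sul}.
\end{enumerate}

Put $p=d-4\geq3$ and $T=(S^1)^p$. The fiber product
\[
\Gamma_p=\{(\gamma_1,\dots,\gamma_p)\in\Lambda^p:\ q(\gamma_1)=\dots=q(\gamma_p)\}
\]
acts on $T$, coordinate by coordinate, by orientation preserving analytic diffeomorphisms.

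\begin{lemma}
\label{integral}
The group $\Gamma_p$ is nowhere ergodic.
\end{lemma}

\begin{proof}
Let $Z\subset S^1$ be the set of points with the property in (F4). It is a $\Lambda$-invariant Borel set of full measure. Fix $o\in\mathbb H^2$. For $y\in Z$, choose $\gamma_j\in\Lambda$ such that $\gamma_jo$ stays at bounded distance from the point at time $j$ on the ray from $o$ to $y$.

The sequence $q(\gamma_j)$ has bounded jumps in the Cayley tree of $Q$, and it eventually leaves every finite set. So it converges to an end $b(y)\in\partial Q$. Two rays ending at $y$ are asymptotic, so $b(y)$ does not depend on $o$ or on the choice of the $\gamma_j$. Thus $b:Z\to\partial Q$ is a Borel map such that
\[
b(\gamma y)=q(\gamma)\,b(y)\qquad\text{for all }\gamma\in\Lambda .
\]

The set $\{(y,y'):b(y)=b(y')\}$ is invariant under $\Lambda$, so by (F3) it has zero or full measure. In the second case $b$ would be constant almost everywhere and $Q$ would fix an end, which is false. Hence this set is null, and so is every level set of $b$.

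For almost every $y=(y_1,\dots,y_p)\in T$, the ends $b(y_1),b(y_2),b(y_3)$ are therefore distinct. Let $\mu(y)\in Q$ be the center of the tripod which they span, and define
\[
\pi(y)=\mu(y)^{-1}b(y_1)\in\partial Q .
\]
An element of $\Gamma_p$ translates the three ends by one and the same element of $Q$. So $\pi$ is invariant. The level set $\{\pi=\eta\}$ is contained in $\{b(y_1)\in Q\eta\}$, which is a countable union of null sets.
\end{proof}

Take $k=2$, and let $V_1,\dots,V_p$ be the coordinate lines of $\R^p$. Every move with $\gamma\in\Gamma_p$ is split. By (F1) and compactness, we can fix $r\leq1/20$ such that on each interval of radius $2r$ some element of $\Lambda$ has derivative larger than $10$.

\begin{lemma}
\label{moves}
Let $\bar c=(\bar z,\bar y)$ and $\bar c'=(\bar z',\bar y')$ be points of $C_0$.
\begin{enumerate}
\item For each $i=0,\dots,p$ there is a move with $\gamma\in\Gamma_p$ which is adapted at $\bar c$ to
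\[
\Big(\bigoplus_{l<i}V_l,\ V_i,\ \bigoplus_{l>i}V_l\Big).
\]
\item There is a move with $\gamma\in\Gamma_p$ which connects $\bar c$ to $\bar c'$ along $V$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $\kappa\in\Lambda$ is hyperbolic, then on every closed interval which avoids its repelling point, the powers $\kappa^\nu$ converge in the $C^1$-topology to the constant map given by its attracting point.

For $i=0$ take $G(z,y)=(10(z-\bar z),y)$ and $K=10$.

Let $i\geq1$. Choose $\gamma_i\in\Lambda$ with $\gamma_i'>10$ on the interval of radius $2r$ around $\bar y_i$, and put $K=\max\gamma_i'$. This gives (M2). For $l\neq i$ we take $\gamma_l=\gamma_i\kappa_l^\nu$, where $\nu$ is large and $\kappa_l\in\Lambda_0$ is a hyperbolic element chosen by (F2) as follows.
\begin{itemize}
\item For $l>i$, the repelling point of $\kappa_l$ lies outside the interval of radius $2r$ around $\bar y_l$. Then $\gamma_l$ contracts this interval, and (M3) holds.
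\item For $1\leq l<i$, the repelling point of $\kappa_l$ lies within $r/20$ of $\bar y_l$. Choose $y_l'$ such that the interval of radius $2r$ around it avoids the image by $\gamma_i$ of the attracting point of $\kappa_l$. On this interval $\gamma_l^{-1}=\kappa_l^{-\nu}\gamma_i^{-1}$ is $C^1$-close to the constant map given by the repelling point.
\end{itemize}
On $V_0$ take $z\mapsto20K(z-\bar z)$. With $c_1'=(0,y_1',\dots,y_{i-1}')$, suitably lifted, (M1) and (M4) hold. Since $q(\gamma_l)=q(\gamma_i)$ for all $l$, the element $(\gamma_1,\dots,\gamma_p)$ belongs to $\Gamma_p$.

For the second item take $z\mapsto20(z-\bar z)+\bar z'$ and $\gamma_l=\kappa_l^\nu$, with $\nu$ large. Here $\kappa_l\in\Lambda_0$ has its repelling point within $r/8$ of $\bar y_l$, and its attracting point at distance more than $3r$ from $\bar y_l'$.
\end{proof}

Let $\cS$ be the finite set of moves given by lemma \ref{moves} for all $\bar c,\bar c'\in\cN$ and all $i$. Fix $\theta$ small in the sense of subsection \ref{discs}. Let $\Gamma\subset\Gamma_p$ be the group generated by the elements which occur in $\cS$. It is nowhere ergodic by lemma \ref{integral}. Proposition \ref{realization} gives a manifold of dimension $4+p=d$, a diffeomorphism $f$ verifying items 1 and 3 of theorem A, and a neighborhood $\cU$.

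Let $g\in\cU$ and let $U$ be a non-empty open set. Since $U$ contains an unstable arc, some iterate of $U$ contains an unstable arc of length $\ell$, and hence a based $\{0\}$-disc. Applying proposition \ref{growth} successively for $i=0,\dots,p$, we find $t\geq0$ such that $g^t(U)$ contains a based $V$-disc.

By (S1) for $g^{-1}$, every leaf of $\cW^{ss}$ contains a based backward $\{0\}$-disc. Lemma \ref{crossing} shows that $g^{t+n}(U)$ meets every leaf of $\cW^{ss}$. Since $g$ permutes these leaves, $U$ itself meets all of them. So $\cW^{ss}$ is minimal.

The same argument applies to $g^{-1}$, and shows that $\cW^{uu}$ is minimal. This proves theorem A. \qed

\section{Proof of theorem B}

Put $p=d-3\geq2$ and fix a hyperbolic matrix $B\in SL(p,\Z)$. For small $\tau>0$, consider the analytic diffeomorphism of $T=\T^p$ given by
\[
B_\tau(y)=B\big(y+\tau\sin(2\pi y_1)\,e_1\big).
\]
It is a transitive Anosov diffeomorphism, and its Jacobian at the fixed point $0$ is $1+2\pi\tau\neq1$. The next lemma is essentially in \cite{GO}.

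\begin{lemma}
\label{dissipative}
The group generated by $B_\tau$ is nowhere ergodic.
\end{lemma}

\begin{proof}
Let $J^u$ and $J^s$ be the unstable and stable Jacobians of $B_\tau$. We use the following facts from \cite[Chapter 4]{Bow}. The potentials $-\log J^u$ and $\log J^s$ have pressure zero. Each has a unique equilibrium state, and these states coincide only if the two potentials have the same sums along all periodic orbits. The forward orbit of Lebesgue almost every point is equidistributed for the equilibrium state $\mu^+$ of $-\log J^u$.

The fixed point $0$ shows that $\mu^+$ is not the equilibrium state of $\log J^s$. Therefore
\[
\int\log\det DB_\tau\,d\mu^+=\int\log J^u\,d\mu^++\int\log J^s\,d\mu^+=h(\mu^+)+\int\log J^s\,d\mu^+<0 .
\]
The same holds for $B_\tau^{-1}$. So for almost every $y$, the numbers $J_j(y)=\det DB_\tau^j(y)$ tend to $0$ as $j\to\pm\infty$.

Define $\pi(y)=B_\tau^j(y)$, where $j$ is the least integer at which $J_j(y)$ is maximal. Since $J_j(B_\tau y)=J_{j+1}(y)/J_1(y)$, the map $\pi$ is invariant. Its level sets are orbits, so they are countable.
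\end{proof}

Take $k=1$ and $r=1/20$. Let $V_1$ and $V_2$ be the unstable and stable spaces of $B$, and put $E=V_0\oplus V_1$. As $B$ is topologically mixing on $T$, we can fix $\nu$ with the following two properties:
\begin{itemize}
\item $\|B^{-\nu}|_{V_1}\|$ and $\|B^\nu|_{V_2}\|$ are at most $1/100$;
\item the image by $B^\nu$ of any ball of radius $r/10$ in $T$ meets any other such ball.
\end{itemize}
For $\bar c=(\bar z,\bar y)$ and $\bar c'=(\bar z',\bar y')$ in $\cN$, consider the split moves
\[
\big(10(z-\bar z),B^\nu y\big),\qquad\big(10(z-\bar z),B^{-\nu}y\big),\qquad\big(20(z-\bar z)+\bar z',B^\nu y\big).
\]
The first is adapted to $(\{0\},E,V_2)$ at $\bar c$, and the second is adapted to $(\{0\},V_0\oplus V_2,V_1)$ at $\bar c$. The third connects $\bar c$ to $\bar c'$ along $E$. Indeed, some point within $r/10$ of $\bar y$ is sent by $B^\nu$ within $r/10$ of a lift of $\bar y'$, and $r/10+4r/100<r/4$.

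Let $\cS$ be this finite set of moves, and fix $\theta$ small in the sense of subsection \ref{discs}. Let $\cS_\tau$ be obtained from $\cS$ by replacing $B$ with $B_\tau$. If $\tau$ is small enough, a map which $\frac\theta2$-simulates $\cS_\tau$ also $\theta$-simulates $\cS$, because the difference between the moves can be added to the error term $e$ in (\ref{branch}).

Apply proposition \ref{realization} to the group generated by $B_\tau$, to $\cS_\tau$ and to $\theta/2$. We obtain a diffeomorphism $f$ in dimension $3+p=d$, which is nowhere ergodic by lemma \ref{dissipative}, and a neighborhood $\cU$.

Let $g\in\cU$ and let $U,U'$ be non-empty open sets. For every large $t$ the set $g^t(U)$ contains a based $\{0\}$-disc. Applying proposition \ref{growth} to $n$ consecutive such iterates, we see that $g^t(U)$ contains a based $E$-disc for every large $t$.

In the same way, some $g^{-t'}(U')$ contains a based backward $(V_0\oplus V_2)$-disc. Fixing the $z$-coordinate at that of its center gives a based backward $V_2$-disc. By lemma \ref{crossing}, $g^{t+n+t'}(U)$ meets $U'$ for every large $t$. So $g$ is topologically mixing, and theorem B is proved. \qed

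\section{Proof of theorem C}

Suppose that a conservative diffeomorphism has a physical measure. Its basin is an invariant set of positive volume, on which the Birkhoff averages of continuous functions are constant. The restriction of $m$ to the basin is then ergodic. So every invariant measurable function has a level set of positive volume, and the diffeomorphism is not nowhere ergodic. This proves the first assertion.

For the second we use an argument of Brin \cite{Bri}, see also \cite{Oba}. Let $g$ be a conservative $C^2$-diffeomorphism whose foliation $\cW^{uu}$ is minimal. Let $\varphi\geq0$ be continuous and not identically zero, and put $O=\{\varphi>0\}$. The lower limit $\varphi^-$ of the backward Birkhoff averages of $\varphi$ is constant on each leaf of $\cW^{uu}$.

By Birkhoff's theorem, the set $O\cap\{\varphi^-=0\}$ is null. By the absolute continuity of $\cW^{uu}$, for almost every $x$ it is also null inside the leaf of $x$. This leaf meets the open set $O$, so $\varphi^-(x)>0$. Letting $O$ run over a countable basis of open sets, we conclude that almost every orbit is dense and that almost every ergodic component has full support. \qed

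\section{The construction}
\label{construction}

In this section we prove proposition \ref{realization}.

\medskip
\noindent\textbf{Step 1: the suspension.}
Let $\Sigma$ be a circle if $k=1$. If $k=2$, let $\Sigma$ be a closed oriented analytic surface whose genus is at least the number of generators of $\Gamma$. In both cases there is a surjective homomorphism $\pi_1(\Sigma)\to\Gamma$. Let
\[
N=(\widetilde\Sigma\times T)/\pi_1(\Sigma)
\]
be the associated flat bundle, and let $\mathcal F$ be its horizontal foliation. The manifold $N$ is closed, connected, orientable and analytic, and we fix an analytic volume form on it. The holonomy of $\mathcal F$ need not preserve any measure.

Choose an open disc in $\Sigma$, identify it with $\R^k$, and choose a lift of it to $\widetilde\Sigma$. This embeds $C=\R^k\times T$ in $N$.

Every isotopy of $\Sigma$ starting at the identity lifts horizontally to $N$. We call the final map of such a lift \emph{admissible}. Admissible maps form a group.

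Each $G\in\cS$ agrees on $C_1$ with an admissible map. To see this, drag the ball $\{|z|\leq2\}$ along a loop with holonomy $\gamma$, so that its final position is given by $z\mapsto sz+z_0$, and apply the isotopy extension theorem. By compactness, there are also finitely many admissible maps such that each point of $N$ is sent into $\{|z|<1/2\}\times T$ by one of them. Let $\hat\cS$ consist of these two finite families and of the inverses of their elements.

Freezing the generator of an isotopy on short time intervals, we find vector fields $Y_1,\dots,Y_J$ on $N$ with the following properties. Each is the horizontal lift of a vector field on $\Sigma$. Each element of $\hat\cS$ is as $C^1$-close as we wish to a composition of their time-one maps. Put $Y_0=0$, and let $\phi_j^t$ be the flow of $Y_j$.

\medskip
\noindent\textbf{Step 2: the diffeomorphism.}
Let $M=\T^2\times N$, with the product volume. Let $A$ be a large power of $\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$, with eigenvalues $\lambda>1$ and $\lambda^{-1}$. Use linear coordinates $(\xi,\zeta)$ along its unstable and stable directions, scaled so that $R=[-3,3]^2$ embeds in $\T^2$. This gives the embedding of $[-2,2]^2\times C$ in $M$.

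Put $x_0=0$ and choose distinct points $x_1,\dots,x_J\in\T^2\setminus R$. Choose smooth functions $H_1,\dots,H_J$ on $\T^2$, whose supports are pairwise disjoint and disjoint from $R$, such that $H_j(x_j+(\xi,\zeta))=\xi$ for small $(\xi,\zeta)$. Define a vector field on $M$ by
\begin{equation}
\label{field}
X=\sum_{j=1}^J\Big((\partial_\xi H_j)\,Y_j-H_j\,(\dv Y_j)\,\partial_\xi\Big).
\end{equation}
The function $H_j$ depends only on the point of $\T^2$, and $Y_j$ only on the point of $N$. So the two terms of each summand have divergences $\pm(\partial_\xi H_j)\dv Y_j$, and $\dv X=0$. Also, $X$ is tangent to $\T^2\times L$ for each leaf $L$ of $\mathcal F$.

Let $\Phi$ be the time-$\varepsilon$ map of $X$, where $1/\varepsilon$ is a large integer, and define
\[
f=(A\times\mathrm{id})\circ\Phi .
\]
Then $f$ is conservative and maps each set $\T^2\times L$ to itself.

A $\Gamma$-invariant function on $T$ defines a function on $N$ which is constant on the leaves of $\mathcal F$, and hence an $f$-invariant function on $M$. If the level sets of the first are null, then so are those of the last, by Fubini's theorem. This proves item 3.

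We choose $\varepsilon$ first and $\lambda$ afterwards. If $\varepsilon$ is small, $\Phi$ is $C^1$-close to the identity. If moreover $\lambda$ is large, the cone criterion shows that $f$ is partially hyperbolic. Its bundles $E^{uu}$, $E^{ss}$ and $E^c$ are as close as we wish to $\R\partial_\xi$, $\R\partial_\zeta$ and $TN$. The derivative and its inverse have norm at most $2$ along $E^c$, while the strong bundles are expanded and contracted by a factor at least $\lambda/2$. So $f$ is center bunched, which is item 1.

\medskip
\noindent\textbf{Step 3: the branches.}
Let $\mathrm{Jac}_j$ be the Jacobian of $\phi_j^\varepsilon$. Near $\{x_j\}\times N$ we have $X=Y_j-\xi\,(\dv Y_j)\,\partial_\xi$. So for small $(\xi,\zeta)$,
\begin{equation}
\label{local}
\Phi\big(x_j+(\xi,\zeta),\,c\big)=\big(x_j+(\xi/\mathrm{Jac}_j(c),\,\zeta),\ \phi_j^\varepsilon(c)\big).
\end{equation}
For $j=0$ this holds for all $(\xi,\zeta)\in R$.

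Each $\hat G\in\hat\cS$ is $C^1$-close to a composition $\phi^\varepsilon_{j_{n-1}}\circ\dots\circ\phi^\varepsilon_{j_0}$. Inserting the index $0$ as needed, we may assume that $j_0=0$ and that $n$ is the same for all $\hat G$. Put $j_n=0$.

Fix a small $\delta>0$. Since the linear flow along $\partial_\xi$ is minimal, we can write
\[
Ax_{j_i}=x_{j_{i+1}}+(-u_i,v_i)\quad\text{in }\T^2,
\]
where $|v_i|\leq\delta$ and $|u_i|$ is bounded in terms of $\delta$ only, independently of $\lambda$. Wherever (\ref{local}) holds, $f$ sends $(x_{j_i}+(\xi_i,\zeta_i),c_i)$ to $(x_{j_{i+1}}+(\xi_{i+1},\zeta_{i+1}),c_{i+1})$, provided that
\[
\xi_i=\lambda^{-1}\,\mathrm{Jac}_{j_i}(c_i)\,(\xi_{i+1}+u_i),\qquad
\zeta_{i+1}=\lambda^{-1}\zeta_i+v_i,\qquad
c_{i+1}=\phi^\varepsilon_{j_i}(c_i).
\]

Given $(\xi_n,\zeta_0,c_0)\in[-2,2]^2\times N$, these equations determine all the other variables. As $\lambda\to\infty$, the functions $\xi_0,\dots,\xi_{n-1}$ tend to $0$ in the $C^1$-topology, and each function $\zeta_{i+1}-v_i$ does the same. So for small $\delta$ and large $\lambda$, formula (\ref{local}) applies at every step.

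We obtain a map $(\xi',\zeta,c)\mapsto(\xi,\zeta',c')$ on $[-2,2]^2\times N$ such that
\begin{equation}
\label{global}
f^n(\xi,\zeta,c)=(\xi',\zeta',c').
\end{equation}
This map is as $C^1$-close as we wish to $(\xi',\zeta,c)\mapsto(0,0,\hat G(c))$. We now fix $\lambda$.

For fixed $(\zeta,c)$, the coordinate $\xi'$ in (\ref{global}) is a function of $\xi$ with positive derivative, which maps an interval onto $[-2,2]$. If $g$ is $C^1$-close to $f$, the corresponding function for $g^n$ is monotone on this interval and its image contains $[-1,1]$. Its inverse is $C^1$-close to the inverse for $f^n$, jointly in all the variables. So (\ref{global}) persists for $g$ on $[-1,1]^2\times N$. Restricting $c$ to $C_1$ gives (S2).

For fixed $(\xi',\zeta)$, the map $c\mapsto c'$ is $C^1$-close to $\hat G$, so it is a diffeomorphism of $N$. We may therefore take $c'$ as the independent variable instead of $c$. Then (\ref{global}) reads as a branch of $\hat G^{-1}$ for $g^{-n}$, with $\xi$ and $\zeta$ exchanged. Since $\hat\cS$ is closed under inverses, (S2) also holds for $g^{-1}$.

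\medskip
\noindent\textbf{Step 4: the strong leaves.}
The bundle $E^{uu}$ of $g$ is close to $\R\partial_\xi$, and the linear flow along $\partial_\xi$ is minimal. So there is $\ell_0$ such that each unstable arc of length $\ell_0$ contains a graph $\xi\mapsto(\zeta(\xi),c(\xi))\in[-1,1]\times N$ over $[-1,1]$, with small slope.

Choose $\hat G\in\hat\cS$ which sends $c(0)$ into $\{|z|<1/2\}\times T$, and consider the map (\ref{global}) for $g$ and $\hat G$. Write $\alpha$ for its first component. For each $\xi'\in[-1,1]$, the equation
\[
\xi=\alpha(\xi',\zeta(\xi),c(\xi))
\]
has a unique solution, which is small and depends continuously on $\xi'$. The images by $g^n$ of the corresponding points form a graph over $\xi'\in[-1,1]$, on which $\zeta'$ is small and $c'$ is close to $\hat G(c(0))$. This graph is tangent to $E^{uu}$, so its slope is small.

If $\ell$ is large, every unstable arc of length $\ell$ is the image by $g^n$ of an arc of length at least $\ell_0$. This proves (S1) for $g$. The proof for $g^{-1}$ is the same. So item 2 holds on a neighborhood $\cU$ of $f$.

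\medskip
\noindent\textbf{Step 5: analyticity.}
In (\ref{field}), replace the functions $H_j$, and the vector fields on $\Sigma$ which define the $Y_j$, by analytic ones which are $C^2$-close to them. The new field $X$ is analytic and $C^1$-close to the old one. It is still divergence free and tangent to the sets $\T^2\times L$, since these two properties hold for any choice of the $H_j$ and of the horizontal fields $Y_j$. The resulting diffeomorphism is analytic and conservative, belongs to $\cU$, and verifies items 1 and 3. This completes the proof of proposition \ref{realization}. \qed

\end{document}
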